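\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{enumerate}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{rem}[defi]{Remark}
\newcommand{\V}{\mathbb V}
\newcommand{\F}{\mathbb F}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{Split extensions and undecidability of commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a given group law implies commutativity, by means of a law of Tarski monsters which forces every split extension to act on its kernel by pointwise inner automorphisms.
\end{abstract}

\subsection*{Introduction}

One of the first exercises in group theory is to show that a group satisfying the law $x^2=1$ is abelian. Many other laws have the same effect, and it is natural to ask for a method which solves all the exercises of this kind. We shall prove that there is none: \emph{no algorithm decides, for a given group word $w$, whether every group satisfying the law $w=1$ is abelian}.

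The question is tied to Problem 5 of Hanna Neumann \cite{N}, on the existence of a non-abelian variety whose finite groups are all abelian. If there were no such variety, we would get an algorithm by looking simultaneously for a derivation of $xy=yx$ and for a finite counterexample. Olshanskii \cite{O85} showed that such a variety exists, and continuum many were found by Kozhevnikov \cite{Ko} and by Ivanov and Storozhev \cite{IS}. In another direction, Kleiman \cite{Kl} proved that it is undecidable whether one group law implies another. His varieties are soluble, and for soluble varieties the double search does decide commutativity. As far as we know, the general question has remained open; see \cite{KS} for a survey of decision problems in varieties.

Bourn and Gray \cite{BG} observed that the normalizer of a subobject is a universal split extension with that subobject as kernel. A condition on all the normalizers of a variety is thus a condition on all its split extensions. We consider the condition that they act by pointwise inner automorphisms. It amounts to a single law, and a non-abelian variety satisfying it contains a non-abelian simple group. We find one such law which holds throughout a large family of Olshanskii's Tarski monsters, and which moreover converts their universal sentences into laws. The elements of these monsters have two possible prime orders, and this leaves enough room to record a tiling of the plane. What we need about the monsters is quoted from \cite{O} in Theorem \ref{ols}.

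The method has two further consequences. First, nilpotency, solubility and local finiteness cannot be recognized from a law either, even in a fixed finite exponent. Secondly, the classical Tarski monster of exponent $p$ generates a variety which has exactly three subvarieties and is action representable in the sense of \cite{BJK}.

The plan is as follows.\\
Section 1 characterizes the varieties whose split extensions are pointwise inner; Section 2 shows that the monsters generate such a variety; Section 3 produces monsters with prescribed definable subsets; Section 4 proves the undecidability theorem, and Section 5 describes the variety generated by a single monster.

\section{Normalizers and pointwise inner actions}

We write $[x,y]=xyx^{-1}y^{-1}$, and $G'$ for the derived subgroup of $G$. Throughout, $\F$ is the free group on $x,y$. In this section $\V$ is a variety of groups.

\subsection{Normalizers as split extensions}

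A split extension in $\V$ is a semidirect product $X\rtimes B\rightleftarrows B$ with $X\rtimes B$ in $\V$; its kernel is $X$. For $G$ in $\V$, the conjugation action of $G$ on itself gives the split extension $J(G):G\times G\rightleftarrows G$. If $U$ is a subgroup of $G$ with normalizer $N$, the map $(u,g)\mapsto(g,ug)$ gives a monomorphism of split extensions:
$$
\xymatrix@=18pt{
{U\;} \ar@{>->}[r] \ar[d] & U\rtimes N \ar@<2pt>[r] \ar[d] & N \ar@<2pt>[l] \ar[d]\\
{G\;} \ar@{>->}[r]_-{(0,1)} & G\times G \ar@<2pt>[r] & G \ar@<2pt>[l]
}
$$
This is the cartesian map above $U\rightarrowtail G$ by which normalizers are described in \cite{BG}. In particular the upper row lies in $\V$.

\begin{defi}
A split extension $X\rtimes B\rightleftarrows B$ is pointwise inner when $gyg^{-1}$ is conjugate to $y$ in $X$ for all $g\in B$ and $y\in X$. A word $c\in\F$ is a centralizing word for $\V$ when $c(x,1)=x$ in $\F$ and $[c(x,y),y]=1$ is a law of $\V$.
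\end{defi}

\subsection{A characterization}

\begin{prop}\label{char}
The following conditions are equivalent:
\begin{enumerate}[(a)]
\item every split extension in $\V$ is pointwise inner;
\item $N_G(U)\subseteq U\cdot C_G(y)$ whenever $G$ is in $\V$, $U\leq G$ and $y\in U$;
\item $\V$ has a centralizing word.
\end{enumerate}
\end{prop}
\proof
$(a)\Rightarrow(b)$ Apply (a) to $U\rtimes N_G(U)$. For $g\in N_G(U)$ we get $u\in U$ with $gyg^{-1}=uyu^{-1}$, so that $u^{-1}g$ centralizes $y$.

$(b)\Rightarrow(c)$ Let $G$ be the free group of $\V$ on $x,y$, and $U$ the normal closure of $y$. By (b) there is a word $u$ in the normal closure of $y$ in $\F$ such that $c=u^{-1}x$ commutes with $y$ in $G$. This $c$ is a centralizing word.

$(c)\Rightarrow(a)$ For $g\in B$ and $y\in X$, the element $c(g,y)$ equals $g$ modulo $X$ and commutes with $y$. So $u=g\,c(g,y)^{-1}$ lies in $X$ and $gyg^{-1}=uyu^{-1}$.
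\endproof

\begin{prop}\label{simple}
A non-abelian variety with a centralizing word contains a non-abelian simple group.
\end{prop}
\proof
Let $U$ be a normal subgroup of a group $G$ of the variety. By (b), every $G$-conjugate of an element of $U$ is a $U$-conjugate of it. Hence the normal subgroups of $U$ are normal in $G$, and $U$ is central as soon as it is abelian.

If $G$ is metabelian, then $G'$ is central. Each subgroup $\gp yG'$ is then abelian and normal, hence central, and $G$ is abelian. It follows that $G'=G''$ for every $G$ in the variety.

Now let $G=\gp{x,y}$ be non-abelian, so that $G'$ is the normal closure of $[x,y]\neq1$. Choose $M$ maximal among the normal subgroups of $G$ which lie in $G'$ and do not contain $[x,y]$. Then $G'/M$ is a minimal normal subgroup of $G/M$. It is simple by the first paragraph and perfect by the second.
\endproof

Non-abelian varieties in which normality is transitive were constructed in \cite{MS}. We shall need a centralizing word with a much more precise behaviour.

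\section{Tarski monsters with two exponents}

In this section we produce a word which takes the value $x$ on the commuting pairs $(x,y)$ of a monster and the value $1$ on all the other pairs.

\subsection{Olshanskii's construction}

We follow \cite[\S\S25--27]{O}; summaries can be found in \cite{OS} and \cite[Section 4]{KOO}. Among the parameters of \cite[\S15.1]{O} we shall meet the small positive numbers $\varepsilon,\zeta$ and the large integers $h,d,n$. Put
$$s=\lfloor 100\zeta^{-1}\rfloor+1,\qquad m_0=\lfloor\varepsilon n\rfloor-1 .$$
Then $s>100$. Since $n$ is the last parameter to be chosen, we may assume $m_0>24s^2$. We fix two primes $p<q<2p$, large enough with respect to $n$ to serve as exponents in \cite[\S25]{O}. In particular $p>2s$ and $p>h$.

Let $F=G(0)$ be the free group on $a,b$, and write $|W|$ for the length of a word $W$. The group $G(i)$ is obtained from $G(i-1)$ as follows, all the conditions being read in $G(i-1)$.
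\begin{enumerate}[(1)]
\item Choose a maximal set of words of length $i$ such that none is conjugate to a power of a shorter word, and none is conjugate to another one or to the inverse of another one. These are the \emph{periods of rank $i$}. In rank $1$ we take $a$ and $b$.
\item For each period $A$ of rank $i$, choose $n_A\in\{p,q\}$ and impose $A^{n_A}=1$.
\item For each such $A$, choose a shortest word $Z$ in every double coset $\gp Ag\gp A\neq\gp A$ which contains a word of length less than $d|A|$. If $a\notin\gp A$ and $Z\notin\gp Aa\gp A$, impose
\begin{equation}\label{ra}
aA^{n}ZA^{n+2}\cdots ZA^{n+2h-2}=1 .
\end{equation}
If $b\notin\gp A\cup\gp Aa\gp A$ and $Z\notin\gp Ab\gp A$, impose
\begin{equation}\label{rb}
bA^{n+1}ZA^{n+3}\cdots ZA^{n+2h-1}=1 .
\end{equation}
\end{enumerate}
The word $Z$ occurs $h-1$ times in each of (\ref{ra}) and (\ref{rb}). Periods are cyclically reduced and are not proper powers in $F$.

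\begin{defi}
A monster is a group $T$ presented on $a,b$ by the relations of all ranks, for some sequence of choices as above.
\end{defi}

The theory of \cite[\S\S25--26]{O} applies to the presentations satisfying condition R, in which the odd exponent $n_A$ may depend on $A$. This condition is verified for (\ref{ra}) and (\ref{rb}) in \cite[\S27]{O}. The constant choice $n_A=p$ gives the classical Tarski monster. We shall use the following facts.

\begin{theo}[Olshanskii]\label{ols}
Let $T$ be a monster.
\begin{enumerate}[(i)]
\item {\rm\cite[\S26]{O}} The group $T$ is infinite. Every element is conjugate to a power of a period, a period $A$ has order $n_A$, and the centralizer of a non-trivial element is cyclic.
\item {\rm\cite[Lemma 25.21]{O}, see also \cite[Lemma 2.4]{OS}} Let $C$ be a period, and let $y\in T$ not commute with $C^s$. Suppose $[C^s,y]$ is conjugate to $A^l$, where $A$ is a period and $|l|\leq n_A/2$. Then $|l|<s$, and the pair $([C^s,y],C^s)$ is conjugate to a pair $(A^l,B)$ with $|B|<d|A|$.
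\item {\rm\cite[Theorem 22.2]{O}} Let $\Delta$ be a reduced diagram over the presentation of $T$, on a sphere with one, two or three holes, with non-empty cyclically reduced boundary labels. If $\Delta$ contains a relator cell, then a long section of some cell has a contiguity subdiagram of rank $0$ and degree at least $\varepsilon$ to the boundary. Consequently a cyclic shift of some boundary label contains $A^{\pm m_0}$ for some period $A$.
\end{enumerate}
\end{theo}

In the sources, (ii) is stated for $y$ shortest in $\gp{C^s}y\gp{C^s}$. This is no restriction, since moving $y$ in that double coset only conjugates the pair $([C^s,y],C^s)$. The last sentence of (iii) holds because the long sections are labelled by words $A^{\pm k}$ with $k\geq n$.

By (i), the non-trivial elements of $T$ have order $p$ or $q$. Neither prime divides $p-1$ or $q-1$, so an element normalizing a cyclic subgroup centralizes it. Also by (i), \emph{if $x$ and $y$ do not commute, then no non-trivial element commutes with both}.

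\subsection{Uniform generation}

For a constant exponent, part (a) below is the property (U) of Osin and Sonkin \cite{OS}. We obtain part (b) by keeping track of exponent sums in a similar argument.

\begin{lemma}\label{uniform}
There are finite sets $\mathcal P\subset\F\times\F$ and $\mathcal C\subset x\F'$ such that, for every monster $T$ and every non-commuting pair $(x_0,y_0)$ in $T$:
\begin{enumerate}[(a)]
\item the pair $(f(x_0,y_0),g(x_0,y_0))$ is conjugate to $(a,b)$ for some $(f,g)\in\mathcal P$;
\item $c(x_0,y_0)=1$ for some $c\in\mathcal C$.
\end{enumerate}
\end{lemma}
\proof
We evaluate the words of $\F$ at $(x_0,y_0)$, and call \emph{relations} those with value $1$. By a \emph{bounded} word we mean one whose length has a bound independent of $T$ and of the pair. We are free to conjugate the pair.

There is an integer $k$, positive and smaller than the order of $x_0$, such that $x_0^k$ is conjugate to $C^s$ for a period $C$. By Theorem \ref{ols}(ii) we may assume
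$$[x_0^k,y_0]=A^l\neq1,\qquad x_0^k=B,\qquad |B|<d|A|.$$
We have $B\notin\gp A$ in $T$. Otherwise $\gp A=\gp{x_0}$ would contain $y_0x_0^{k}y_0^{-1}$, and $y_0$ would normalize $\gp{x_0}$, hence commute with $x_0$. So one of the words $Z$ chosen for $A$ lies in $\gp AB\gp A$. Since $A$ has prime order at most $q$, it is the value of a bounded power $\alpha\in\F'$ of $[x^k,y]$, and $Z$ is the value of a bounded word $\beta=\alpha^ix^k\alpha^j\in x^k\F'$.

Either $a\in\gp A\cup\gp AZ\gp A$ or (\ref{ra}) holds. In both cases $a$ is the value of a bounded word $f$. Either $b\in\gp A\cup\gp Aa\gp A\cup\gp AZ\gp A$ or (\ref{rb}) holds, so $b$ is the value of a bounded word $g$. This proves (a).

For (b), note first that $G(1)$ is perfect. Indeed the relations (\ref{rb}) for $A=a$ and $Z=b^2,b^3$ give $b^{h-1}=1$ in its abelianization, whence $b=1$ there. The relations (\ref{ra}) for $A=b$ and $Z=a^2,a^3$ do the same for $a$.

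Let $Q$ be the quotient of $\F/\F'$ by the relations of length at most $\ell$, where the constant $\ell$ is large enough to cover those which follow. Substituting $f,g$ in the defining relators of $G(1)$ gives bounded relations, so $f$ and $g$ are trivial in $Q$. If $a\notin\gp A$ in $G(|A|-1)$, then either $a\in\gp AZ\gp A$ or (\ref{ra}) holds. Otherwise $b\notin\gp A=\gp Aa\gp A$, since $T$ is not cyclic, and either $b\in\gp AZ\gp A$ or (\ref{rb}) holds. Written in terms of $\alpha,\beta,f,g$, each of these four cases is a bounded relation showing that $x^k$ or $x^{k(h-1)}$ is trivial in $Q$. The order of $x_0$ gives one more bounded relation, and it is prime to $k(h-1)$. So $x$ is trivial in $Q$.

Thus the subgroup generated by the relations of length at most $\ell$ meets $x\F'$. Only finitely many subgroups arise in this way, and we form $\mathcal C$ by choosing an element of $x\F'$ in each of them.
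\endproof

\subsection{A centralizing word}

\begin{theo}\label{word}
There is a word $c\in x\F'$ such that, for all elements $x_0,y_0$ of any monster,
$$c(x_0,y_0)=\begin{cases}x_0&\text{if }[x_0,y_0]=1,\\ 1&\text{if }[x_0,y_0]\neq1.\end{cases}$$
In particular $c$ is a centralizing word for the variety generated by all the monsters.
\end{theo}
\proof
We shall use twice the following remark: if finitely many normal subgroups of $\F$ each map onto a given perfect quotient of $\F$, then so does their intersection, since it contains their iterated commutator.

Let $\Omega$ be the set of homomorphisms $\omega$ from $\F$ to a monster with $\omega([x,y])\neq1$. For $S\subseteq\Omega$, let $N_S$ be the intersection of the kernels of the members of $S$. Partition $\Omega$ into finitely many classes, according to which of the words $e(x,y)$, $e(y,x)$ with $e\in\mathcal C$ are killed. By Lemma \ref{uniform}(b), $\F/N_S$ is perfect for every class $S$.

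We claim that $N_SN_{S'}=\F$ for distinct classes $S,S'$. If not, this product lies in a maximal normal subgroup $M$, and the simple group $\F/M$ is perfect, hence non-abelian. Up to exchanging the classes, there is a word $w\in N_S$ which no member of $S'$ kills. For $\omega\in S'$, the element $\omega(w)$ fails to commute with $\omega(x)$ or with $\omega(y)$, so $\omega$ kills one of the words
$$e(x,w),\quad e(y,w)\qquad(e\in\mathcal C).$$
The intersection of the normal closures of these words therefore lies in $N_{S'}\subseteq M$. But $w\in M$, so each of these words equals $x$ or $y$ modulo $M$, and is non-trivial in the non-cyclic group $\F/M$. Each normal closure then maps onto $\F/M$, which contradicts the remark.

By the claim and the remark, $N_SN_{S'}=\F$ whenever $S$ is a union of classes and $S'$ is a further class. Then $\F/N_{S\cup S'}\cong\F/N_S\times\F/N_{S'}$, and by induction $\F/N_\Omega$ is perfect. So $N_\Omega$ contains an element $c$ of $x\F'$. It vanishes on the non-commuting pairs, and it takes the value $x_0$ on a commuting pair $(x_0,y_0)$, as does every element of $x\F'$.
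\endproof

The set $\mathcal P$ and the word $c$ are fixed from now on.

\section{Definable subsets of monsters}

In this section we use the choice of the exponents $n_A$ to make prescribed sets of words definable without quantifiers.

\subsection{Words of small weight}

The \emph{weight} of an element of $F$ is the least number of cube-free words whose concatenation is its reduced form. Weight is subadditive, is invariant under inversion, and does not increase on passing to a subword. A word of weight $k\geq1$ contains no power $D^{3k}$ with $D$ non-empty, since at most $k-1$ copies of $D$ are cut and each piece contains at most two whole copies.

The proof of (c) below follows that of \cite[Lemma 2.2]{KOO}.

\begin{lemma}\label{free}
Let $T$ be a monster, and let $U,V,W$ be non-trivial elements of $F$ of weight at most $4s^2$.
\begin{enumerate}[(a)]
\item $U\neq1$ in $T$.
\item If $U$ and $V$ are conjugate in $T$, they are conjugate in $F$.
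\item Suppose $U,V,W$ are cyclically reduced, $y\in T$, and $UyVy^{-1}$ is conjugate to $W$ in $T$. Then $y$ is the image of some $X\in F$ such that $UXVX^{-1}$ is conjugate to $W$ in $F$.
\item If $W$ is cyclically reduced and is not a proper power in $F$, then some cyclic shift of $W$ or of $W^{-1}$ is a period.
\end{enumerate}
\end{lemma}
\proof
Cyclic reduction does not increase weight, so we may assume throughout that the three words are cyclically reduced. Their squares have weight at most $8s^2$. Since $m_0-1\geq24s^2$, these squares contain no $(m_0-1)$-th power, and neither do the cyclic shifts of the three words. By Theorem \ref{ols}(iii), a reduced diagram on a sphere with one, two or three holes, with boundary labels among $U^{\pm1},V^{\pm1},W^{\pm1}$, has no relator cell. Discs and annuli give (a) and (b).

For (c), let $X_1$ be a word representing $y$, and take an annular diagram for the conjugacy of $UX_1VX_1^{-1}$ and $W$. Gluing the two boundary arcs labelled by $X_1$ gives a diagram on a sphere with three holes, with boundary labels $U,V,W^{-1}$, in which a simple path labelled by $X_1$ joins the base points of the first two components. The reductions of \cite[\S13]{O} give a reduced diagram with the same boundary labels, in which these base points are joined by a simple path whose label $X$ equals $X_1$ in $T$. This diagram has no relator cell. Cutting it along the path shows that $UXVX^{-1}$ is conjugate to $W$ in $F$.

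For (d), the word $W^{pq}$ is trivial in $T$ but not in $F$, so a reduced disc diagram for it has a relator cell. By Theorem \ref{ols}(iii), after possibly inverting $W$, some $A^{m_0}$ with $A$ a period is a subword of a positive power of $W$. Since $A^{m_0-1}$ is not a subword of $W^2$, we have $(m_0-1)|A|\geq|W|$. Thus $A^{m_0}$ has length at least $|A|+|W|$ and is both $|A|$-periodic and $|W|$-periodic. By the theorem of Fine and Wilf \cite[Chapter 1]{L}, its prefixes of lengths $|A|$ and $|W|$ are powers of a common word. These prefixes are $A$ and a cyclic shift of $W$. Neither is a proper power, so they coincide.
\endproof

\subsection{Marked elements}

Put $\kappa(y)=[a^s,y]$, and call an element $y$ of a monster \emph{marked} when $\kappa(y)^p\neq1$, that is, when $\kappa(y)$ has order $q$.

Let $\mathcal M$ be a set of positive words in $a,b$, each of which has weight at most $30$, begins and ends with $b$, and does not contain $a^5$. We denote by $T(\mathcal M)$ a monster constructed with the following rule: $n_A=q$ if $A$ is a cyclic shift of $\kappa(Y)^{\pm1}$ for some $Y\in\mathcal M$, and $n_A=p$ otherwise. In particular $a$ has order $p$.

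\begin{lemma}\label{marked}
In $T(\mathcal M)$ every member of $\mathcal M$ is marked, and every marked element has the form $a^kY^{\pm1}a^m$ with $Y\in\mathcal M$.
\end{lemma}
\proof
For $Y\in\mathcal M$, the word $\kappa(Y)=a^sYa^{-s}Y^{-1}$ is cyclically reduced, of weight at most $2s+60\leq3s$. It is a positive word followed by a negative one, so it is not a proper power. By Lemma \ref{free}(d) and the rule for $n_A$, it has order $q$.

Conversely, let $y$ be marked. Then $\kappa(y)$ is conjugate to a non-trivial power of a period $A$ with $n_A=q$. By Theorem \ref{ols}(ii) with $C=a$, it is conjugate to $\kappa(Y)^l$ for some $Y\in\mathcal M$ and $0<|l|<s$. The word $\kappa(Y)^l$ has weight at most $3s^2$. By Lemma \ref{free}(c) with $U=a^s$ and $V=a^{-s}$, the element $y$ is represented by a word $X$ such that $\kappa(X)$ is conjugate to $\kappa(Y)^l$ in $F$.

Write $X=a^kX_0a^m$, where $X_0$ is reduced and its first and last letters are $b^{\pm1}$. Then $\kappa(X_0)$ is cyclically reduced and conjugate to $\kappa(X)$. Since $\kappa(X_0^{-1})$ is conjugate to $\kappa(X_0)^{-1}$, it is enough to show that $X_0=Y$ when $l>0$.

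In the cyclic word $\kappa(Y)^l$, the subword $a^s$ occurs only at the beginnings of the $l$ factors. Hence $\kappa(X_0)$ and $\kappa(Y)^l$ agree letter for letter, and $|X_0|+s=l(|Y|+s)$. If $l\geq2$, then $X_0$ begins with $Ya^{-s}Y^{-1}$, so $\kappa(X_0)$ ends with $Ya^{s}Y^{-1}$. But $\kappa(Y)^l$ ends with $Ya^{-s}Y^{-1}$. So $l=1$ and $X_0=Y$.
\endproof

\subsection{Prescribed subsets}

We now remove the ambiguity on $k$, $m$ and the sign. Let $\mathcal W$ be the set of positive words of weight at most $4$ which do not contain $a^4$. By Lemma \ref{free}(a), it maps injectively into every monster.

\begin{prop}\label{define}
From a finite set $\Sigma$ one can compute quantifier-free formulas $\pi_\sigma(x,y,z)$, $\sigma\in\Sigma$, in the language of groups, with the following property. For every family $(S_\sigma)_{\sigma\in\Sigma}$ of subsets of $\mathcal W$, there is a monster $T$ such that
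$$S_\sigma=\{z\in T\mid\pi_\sigma(a,b,z)\}\qquad\text{for all }\sigma\in\Sigma .$$
\end{prop}
\proof
Put $K=6p^2+1$. Choose $2K|\Sigma|$ distinct cube-free positive words $r$ of a common length. This can be done among the subwords of the Thue--Morse word, which is cube-free \cite[Chapter 2]{L} and therefore not ultimately periodic. Call $u=brb$ a \emph{key}, and $ua^4ua^4u$ the \emph{marker} with key $u$. A marker has weight at most $13$. Enumerate the markers as \emph{left markers} $L_{\sigma,i}$ and \emph{right markers} $R_{\sigma,j}$, with $\sigma\in\Sigma$ and $1\leq i,j\leq K$. Let $\pi_\sigma(a,b,z)$ be the formula
$$\bigwedge_{1\leq i,j\leq K}\kappa(L_{\sigma,i}\,z\,R_{\sigma,j})^p\neq1 ,$$
and obtain $\pi_\sigma(x,y,z)$ by writing $x,y$ for $a,b$. Given the family $(S_\sigma)$, take $T=T(\mathcal M)$ with
$$\mathcal M=\{L_{\sigma,i}\,g\,R_{\sigma,j}\mid\sigma\in\Sigma,\ g\in S_\sigma,\ 1\leq i,j\leq K\}.$$
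By Lemma \ref{marked}, the elements of $S_\sigma$ satisfy $\pi_\sigma$. For the converse we need the following fact about $F$.

\medskip
\noindent$(*)$ \emph{Let $R\neq R'$ be right markers and $Y,Y'\in\mathcal M$. If $Y^{-1}Y'$ is conjugate to $R^{-1}R'$ in $F$, then $Y=UR$ and $Y'=UR'$ for a positive word $U$.}
\medskip

Write $Y=PMQ$ and $Y'=PM'Q$, where $Q$ is the longest common suffix and $P$ is the longest common prefix of what remains. Then $M^{-1}M'$ is a cyclically reduced conjugate of $Y^{-1}Y'$. In the same way write $R=P_0M_0Q_0$ and $R'=P_0M_0'Q_0$. The keys $u,u'$ of $R,R'$ are distinct and of equal length, so $P_0$ and $Q_0$ are shorter than they are. Thus $M_0$ contains $a^4ua^4$ and $M_0'$ contains $a^4u'a^4$. Comparing the negative parts and the positive parts of the two cyclic words gives $M=M_0$ and $M'=M_0'$.

A member of $\mathcal M$ has exactly four occurrences of $a^4$. The three words between them are its left key, a word longer than any key, and its right key. Since $Y$ contains $a^4ua^4$, it follows that $Y=UR$ for some $U$; likewise $Y'=U'R'$. Then $Q=Q_0$ and $UP_0=P=U'P_0$, which proves $(*)$. Reading from right to left gives the corresponding statement for left markers $L\neq L'$: if $YY'^{-1}$ is conjugate to $LL'^{-1}$, then $Y=LU$ and $Y'=L'U$.

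Now let $z\in T$ satisfy $\pi_\sigma$, and drop the index $\sigma$ from the markers. By Lemma \ref{marked}, for each cell $(i,j)$ of a $K\times K$ array we can write
$$L_izR_j=a^kY_{ij}^{e}a^m,\qquad Y_{ij}\in\mathcal M,\quad0\leq k,m<p,\quad e=\pm1 .$$
Colour the cell by $(k,m,e)$; there are $2p^2$ colours. At most $4p^2K$ cells have a colour which occurs at most twice in their row, and at most $2p^2K$ have a colour which occurs only once in their column. As $6p^2K<K^2$, there are four distinct cells $(i,j)$, $(i,j')$, $(i,j'')$, $(i',j)$ with one colour $(k,m,e)$. In $T$ we get
\begin{equation}\label{row}
R_j^{-1}R_{j'}=a^{-m}\,Y_{ij}^{-e}Y_{ij'}^{e}\,a^m .
\end{equation}
By Lemma \ref{free}(a) and (b), the words $R_j^{-1}R_{j'}$ and $Y_{ij}^{-e}Y_{ij'}^e$ are non-trivial and conjugate in $F$.

If $e=-1$, the second word is conjugate to $Y_{ij'}^{-1}Y_{ij}$, and $(*)$ shows that $Y_{ij}$ ends with $R_{j'}$. For the same reason it ends with $R_{j''}$, which is impossible. So $e=1$. By $(*)$, the word $Y_{ij}$ ends with $R_j$, and $Y_{ij}^{-1}Y_{ij'}=R_j^{-1}R_{j'}$ in $F$. Now (\ref{row}) says that $a^m$ commutes with $R_j^{-1}R_{j'}$ in $T$. If $m\neq0$, then $a$ commutes with it in $T$, hence in $F$ by Lemma \ref{free}(a). This is false, because $R_j^{-1}R_{j'}$ is non-trivial and has total exponent sum zero. So $m=0$.

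In the same way, the equality $L_iL_{i'}^{-1}=a^kY_{ij}Y_{i'j}^{-1}a^{-k}$ shows that $Y_{ij}$ begins with $L_i$ and that $k=0$. Therefore $L_izR_j=Y_{ij}=L_igR_j$ for some $g\in S_\sigma$, and $z=g$.
\endproof

\section{Undecidability of commutativity}

In this section we reduce the domino problem to the question whether a law implies commutativity.

\subsection{Universal sentences and laws}

McKenzie \cite{McK} used a discriminator operation to turn first-order sentences into identities. The word $c$ will play a similar part here, together with the familiar use of commutators to express disjunctions.

\begin{prop}\label{transfer}
From a universal sentence $\Phi$ in the language of groups one can compute a word $w_\Phi$, lying in the derived subgroup of a free group, such that:
\begin{enumerate}[(a)]
\item every monster which satisfies $\Phi$ satisfies the law $w_\Phi=1$;
\item every non-abelian simple group which satisfies the law $w_\Phi=1$ satisfies $\Phi$;
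\item if some non-abelian group satisfies the law $w_\Phi=1$, then some non-abelian simple group does.
\end{enumerate}
\end{prop}
\proof
Write $\Phi$ as a finite conjunction of universally quantified clauses
$$u_1=1\vee\dots\vee u_k=1\vee v_1\neq1\vee\dots\vee v_m\neq1 .$$
For such a clause take new variables $x,y$, and let $r_1,\dots,r_t$ be the list
$$[x,y],\quad u_1,\dots,u_k,\quad c(x,v_1),\ c(y,v_1),\ \dots,\ c(x,v_m),\ c(y,v_m).$$
With further new variables $z_2,\dots,z_t$, put $\gamma_1=r_1$ and $\gamma_i=[\gamma_{i-1},z_ir_iz_i^{-1}]$. Let $w_\Phi$ be the product of $[c(x,y),y]$ and of the words $\gamma_t$ of all the clauses, written in pairwise disjoint sets of variables. The law $w_\Phi=1$ is equivalent to the conjunction of the laws given by its factors.

(a) The first factor is a law of every monster by Theorem \ref{word}. Suppose a clause holds in a monster, and give values to all the variables. If $[x,y]\neq1$ and no $u_i$ is trivial, then some $v_j$ is non-trivial. It fails to commute with $x$ or with $y$, so $c(x,v_j)=1$ or $c(y,v_j)=1$. In every case some $r_i$ is trivial, and so is $\gamma_t$.

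(b) Suppose a clause fails in a non-abelian simple group, at values for which all $u_i\neq1$ and all $v_j=1$. Choose $x,y$ which do not commute. As $c(x,1)=x$ and $c(y,1)=y$, no $r_i$ is trivial. The conjugates of $r_i$ generate the group, whose centre is trivial, so we can choose $z_2,\dots,z_t$ successively to make every $\gamma_i$ non-trivial.

(c) The variety defined by $w_\Phi=1$ has the centralizing word $c$, and Proposition \ref{simple} applies.
\endproof

\subsection{Tilings}

A \emph{domino system} is a finite set $\Theta$ with two relations $H,V\subseteq\Theta\times\Theta$. A \emph{tiling} is a map $\tau:\mathbb N\times\mathbb N\to\Theta$ such that
$$(\tau(i,j),\tau(i+1,j))\in H,\qquad(\tau(i,j),\tau(i,j+1))\in V$$
for all $i,j\geq0$. By Berger's theorem \cite{Be}, no algorithm decides whether a domino system has a tiling. (By compactness, tiling the quadrant is equivalent to tiling the plane.) We shall realize the two directions of the grid by multiplication on the left and on the right.

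\begin{lemma}\label{tile}
From a domino system one can compute a universal formula $\Psi(x,y)$ such that:
\begin{enumerate}[(a)]
\item if $\Psi$ holds for some pair of elements of some group, then there is a tiling;
\item if there is a tiling, then $\Psi(a,b)$ holds in some monster.
\end{enumerate}
\end{lemma}
\proof
Let $\Sigma=\Theta\times\{x,y\}\times\{x,y\}$, and abbreviate the formulas of Proposition \ref{define} to $\pi_\sigma(z)$. Let $\Psi(x,y)$ say that $\pi_\sigma(yx^3y)$ holds for some $\sigma$, that no $z$ satisfies two different formulas $\pi_\sigma$, and that for all $z$ and all $(\theta,\lambda,\rho)\in\Sigma$:
\begin{align*}
\pi_{(\theta,\lambda,\rho)}(z)&\ \Longrightarrow\ \bigvee_{(\theta,\theta')\in H,\ \lambda'\in\{x,y\}}\pi_{(\theta',\lambda',\rho)}(\lambda z),\\
\pi_{(\theta,\lambda,\rho)}(z)&\ \Longrightarrow\ \bigvee_{(\theta,\theta')\in V,\ \rho'\in\{x,y\}}\pi_{(\theta',\lambda,\rho')}(z\rho).
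\end{align*}

(a) Let $D$ be the set of elements which satisfy some $\pi_\sigma$. It contains $z_0=yx^3y$, and each $z\in D$ has a unique label $(\theta(z),\lambda(z),\rho(z))$. The maps $\alpha(z)=\lambda(z)z$ and $\beta(z)=z\rho(z)$ send $D$ into $D$. The first preserves $\rho$ and the second preserves $\lambda$, so
$$\alpha\beta(z)=\lambda(z)\,z\,\rho(z)=\beta\alpha(z).$$
Hence $\tau(i,j)=\theta(\alpha^i\beta^j(z_0))$ is a tiling.

(b) Let $t_0t_1t_2\cdots$ be the Thue--Morse word in $a,b$, and put
$$g_{ij}=t_{i-1}\cdots t_1t_0\;ba^3b\;t_0t_1\cdots t_{j-1}\qquad(i,j\geq0).$$
These words belong to $\mathcal W$. They are pairwise distinct, since $a^3$ occurs exactly once in each. We have $g_{00}=ba^3b$, $g_{i+1,j}=t_ig_{ij}$ and $g_{i,j+1}=g_{ij}t_j$. Given a tiling $\tau$, identify the symbols $x,y$ with $a,b$ and set
$$S_{(\theta,\lambda,\rho)}=\{g_{ij}\mid\tau(i,j)=\theta,\ t_i=\lambda,\ t_j=\rho\}.$$
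The monster given by Proposition \ref{define} for this family satisfies $\Psi(a,b)$.
\endproof

\subsection{The main theorem}

\begin{theo}\label{main}
No algorithm decides, for a given group word $w$, whether the law $w=1$ implies commutativity, and none decides whether it is equivalent to commutativity. More precisely, from a domino system one can compute a word $w$ such that:
\begin{enumerate}[(a)]
\item if there is no tiling, the law $w=1$ defines the variety of all abelian groups;
\item if there is a tiling, the law $w=1$ holds in some monster.
\end{enumerate}
\end{theo}
\proof
With $\Psi$ as in Lemma \ref{tile} and $\mathcal P$ as in Lemma \ref{uniform}, consider the sentence
$$\forall x\,\forall y\ \Big([x,y]=1\ \vee\bigvee_{(f,g)\in\mathcal P}\Psi\big(f(x,y),g(x,y)\big)\Big).$$
After renaming the bound variables of the disjuncts and moving their quantifiers to the front, it becomes a universal sentence $\Phi$. Put $w=w_\Phi$. The integers $p,s$, the set $\mathcal P$ and the word $c$ do not depend on the domino system, so $w$ is computable from it.

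(a) The law $w=1$ holds in all abelian groups. If it held in a non-abelian group, then $\Phi$ would hold in a non-abelian simple group by Proposition \ref{transfer}(c) and (b). Some pair in that group would satisfy $\Psi$, and Lemma \ref{tile}(a) would give a tiling.

(b) By Lemma \ref{tile}(b) there is a monster $T$ in which $\Psi$ holds for $(a,b)$, hence for all the conjugates of this pair. By Lemma \ref{uniform}(a), $T$ satisfies $\Phi$. By Proposition \ref{transfer}(a), it satisfies $w=1$.

Monsters are not abelian, so the first assertion follows from Berger's theorem.
\endproof

\begin{coro}
No algorithm decides, for a given word $w$, whether the variety defined by $x^{pq}=1$ and $w=1$ is abelian. The same holds for each of the following properties: being nilpotent, being soluble, being locally finite, being generated by a finite group.
\end{coro}
\proof
In case (a) of Theorem \ref{main}, this variety is generated by the cyclic group of order $pq$ and has all these properties. In case (b) it contains a monster, which is infinite, finitely generated and perfect, so it has none of them.
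\endproof

\begin{rem}
The number of variables of $w$ grows with the domino system. Our argument does not settle the problem for laws in two variables.
\end{rem}

\section{The variety generated by a monster}

In this section $T$ is any monster and $\var T$ is the variety which it generates.

\subsection{Subvarieties}

By \cite{Ko}, there are continuum many non-abelian varieties of large prime exponent whose proper subvarieties are abelian. It turns out that the classical Tarski monster generates a variety of this kind.

\begin{theo}
Every non-abelian simple group in $\var T$ contains a copy of $T$, and every proper subvariety of $\var T$ is abelian. When $n_A=p$ for all $A$, the variety $\var T$ has exactly three subvarieties.
\end{theo}
\proof
Let $S$ be a non-abelian simple group in $\var T$. By Proposition \ref{transfer}(a) and (b), it satisfies every universal sentence true in $T$. Fix a non-commuting pair $(x_0,y_0)$ in $S$. Suppose that, for each $(f,g)\in\mathcal P$, the assignment $a\mapsto f(x_0,y_0)$, $b\mapsto g(x_0,y_0)$ fails to define an embedding of $T$. Then for each $(f,g)$ there is an equation or inequation $\chi_{f,g}$ which holds for $(a,b)$ and fails for this pair of values. The sentence
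$$\forall x\,\forall y\ \Big([x,y]=1\ \vee\bigvee_{(f,g)\in\mathcal P}\chi_{f,g}\big(f(x,y),g(x,y)\big)\Big)$$
holds in $T$ by Lemma \ref{uniform}(a) and fails in $S$, a contradiction.

By Proposition \ref{simple}, every non-abelian subvariety contains such a group $S$, and hence contains $T$. In exponent $p$ there are just two abelian varieties.
\endproof

\subsection{Action representability}

A variety $\V$ is \emph{action representable} \cite{BJK} when, for each $X$ in $\V$, the functor sending $B$ to the set of isomorphism classes of split extensions $X\rtimes B\rightleftarrows B$ in $\V$ is representable. The abelian varieties and the variety of all groups have this property, and we know of no earlier example among the other varieties of groups; see \cite{Ma} for negative results on soluble and nilpotent groups.

Let $L(X)$ be the group of \emph{locally inner} automorphisms of $X$, that is, of those which agree with an inner automorphism on each finite subset.

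\begin{theo}
The variety $\var T$ is action representable, and the split extensions with kernel $X$ are represented by $L(X)$.
\end{theo}
\proof
Put $c_0=x$ and $c_k=c(c_{k-1},y_k)$. By Theorem \ref{word}, the value of $c_k$ in $T$ is $x$ if $x$ commutes with $y_1,\dots,y_k$, and is $1$ otherwise. So $[c_k,y_i]=1$ is a law of $T$ for $i\leq k$. Moreover $c_k$ equals $x$ modulo the normal closure of $y_1,\dots,y_k$. The argument for $(c)\Rightarrow(a)$ in Proposition \ref{char} now shows that every split extension in $\var T$ acts on its kernel by locally inner automorphisms.

Conversely, let $X$ be in $\var T$. We claim that $X\rtimes L(X)$ is in $\var T$. Evaluate a law of $T$ at elements $(u_i,\alpha_i)$ of this group, with result $(u,\alpha)$, and let $y\in X$. The computation of $u$ and of $\alpha(y)$ involves only finitely many values of the maps $\alpha_i^{\pm1}$. So it is unchanged when each $\alpha_i$ is replaced by conjugation by a suitable $g_i\in X$. It then takes place in the middle term $X\rtimes X\cong X\times X$ of $J(X)$, where the law holds. Hence $u=1$ and $\alpha(y)=y$, which proves the claim.

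In particular $L(X)$ is in $\var T$. For $B$ in $\var T$ and any homomorphism $B\to L(X)$, the group $X\rtimes B$ embeds in $(X\rtimes L(X))\times B$, and so lies in $\var T$. The natural bijection between split extensions of groups and homomorphisms $B\to\operatorname{Aut}X$ therefore restricts to a bijection between split extensions in $\var T$ and homomorphisms $B\to L(X)$.
\endproof

\noindent MSC (AMS classification): 20E10; 20F10; 20F06; 03D35; 18E13

\noindent Keywords: Variety of groups; Group law; Undecidability; Normalizer; Split extension; Tarski monster; Domino problem; Action representability

\end{document}
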